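\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\title[Finitely generated Kleinian groups in space]{On finitely generated Kleinian groups in space\\ and the discreteness problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{cl}{Claim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}^{n+1}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Nov}{\mathrm{Nov}}
\numberwithin{equation}{section}
\subjclass{Primary: 30F40; Secondary: 20F10, 20F65, 20H10, 22E40.}
\keywords{Discrete M\"obius group; Combination theorem; Algebraic fibring;
Ahlfors' finiteness theorem; Proper conjugation; Maximal subgroup; Discreteness problem.}

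\begin{document}

\begin{abstract}
We prove that in a closed arithmetic hyperbolic manifold of simplest type and of dimension at least four, the complement of a convex cocompact piece virtually fibres algebraically, with prescribed values on the piece. By combining the fibres, we obtain for every $n\geq 3$ finitely generated discrete M\"obius groups of $\bar\R^n$ whose Kleinian manifolds have infinitely many components, others which are conjugate to proper subgroups of themselves, and others which are maximal of infinite index in lattices. We also show that no algorithm decides the discreteness of M\"obius groups of $\bar\R^n$ given by algebraic matrices.
\end{abstract}

\maketitle

\section{Introduction}

For classical Kleinian groups, finite generation has strong geometric and algebraic consequences. The first of these to be discovered was Ahlfors' finiteness theorem. We record a part of it together with two later results.

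\begin{thm}\label{classical}
Let $K\subset PSL_2\C$ be a finitely generated, torsion-free, non-elementary discrete group with region of discontinuity $\Omega(K)$. Then the following hold.
\begin{enumerate}
\item {\rm (Ahlfors \cite{Ah})} $\Omega(K)/K$ has finitely many components.
\item {\rm (Ohshika-Potyagailo \cite{OP})} $K$ is not conjugate in $PSL_2\C$ to a proper subgroup of itself.
\item {\rm (Glasner-Souto-Storm \cite{GSS})} $K$ is not a maximal subgroup of infinite index in a lattice.
\end{enumerate}
\end{thm}

In this generality, (2) and (3) depend on the tameness theorem \cite{Ag1, CG}. Matsuzaki-Yabuki \cite{MY} proved (2) in all dimensions for groups of divergence type. The background of (3) is the theorem of Margulis-Soifer \cite{MS} that lattices do have maximal subgroups of infinite index, which left open whether these can be finitely generated.

For the M\"obius group $M(\bar\R^n)$ with $n\geq3$, the Klein-Maskit combination theorem was established by Li-Ohshika-Wang \cite{LOW}, for amalgamation over geometrically finite subgroups. Phenomena peculiar to higher dimensions appear when one combines geometrically infinite groups along infinitely generated subgroups. Working with fibres of hyperbolic $3$-manifolds, Kapovich-Potyagailo \cite{KP} found a finitely generated $K\subset M(\bar\R^3)$ for which a component of $\Omega(K)/K$ has infinitely generated fundamental group, and Kapovich \cite{Ka1} found one with infinitely many cusps. See \cite{BM, IMM, Ka2, Sun} for further developments. A general source of finitely generated geometrically infinite groups is Kielak's virtual fibring theorem \cite{Ki}, but it gives no control over which subgroups lie in the fibre.

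In this paper we obtain such control, and use it to show that all three parts of Theorem \ref{classical} fail in every higher dimension. By a \emph{standard lattice} we mean a cocompact arithmetic lattice defined by a quadratic form (see \S2.1). These exist for every $n$.

\begin{thm}\label{failure}
Let $n\geq 3$. Every standard lattice $G\subset M(\bar\R^n)$ contains finitely generated torsion-free subgroups $K_1,K_2,K_3$ with the following properties.
\begin{enumerate}
\item $\Omega(K_1)/K_1$ has infinitely many components, each of which is a closed hyperbolic $n$-manifold.
\item There is $t\in G$ such that $tK_2t^{-1}$ is a proper subgroup of $K_2$, and $\langle K_2,t\rangle$ has finite index in $G$.
\item $K_3$ is a maximal subgroup of infinite index in a finite-index subgroup $\Gamma$ of $G$. In fact $\Gamma$ acts $l$-transitively on $\Gamma/K_3$ for every $l$.
\end{enumerate}
\end{thm}

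Combination theorems are sufficient conditions for discreteness, and one would like to have a procedure which settles discreteness in every case. Gilman-Maskit \cite{GM} gave one for two-generator subgroups of $PSL_2\R$. Kapovich \cite{Ka3} proved that there is none for $PSL_2\C$ in the Blum-Shub-Smale model, where the inputs are arbitrary real numbers. That result does not concern matrices with algebraic entries, which are the ones that can be given to a Turing machine. For these we prove the following.

\begin{thm}\label{undecidable}
For every $n\geq3$ there is a real number field $\mathbb F$ such that no algorithm decides whether a given finite subset of $M(\bar\R^n)=SO_0(n+1,1)$, with entries in $\mathbb F$, generates a discrete group.
\end{thm}

Both theorems are consequences of a relative fibring theorem (Theorem \ref{main}), which is proved in \S4 after geometric preparations in \S3. The deductions are carried out in \S5.

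Among abstract hyperbolic groups, phenomena like (2) and (3) can be produced by Rips' construction \cite{Ri}. Here the ambient group is a given lattice, in any dimension from four on. We make no claim that the groups $K_i$ are finitely presented, and Theorem \ref{undecidable} says nothing about $n=2$.

\section{Preliminaries}

\subsection{Standard lattices}
Throughout, $n\geq3$, and $M(\bar\R^n)$ is identified with the group of orientation-preserving isometries of $\hyp$. The limit set of a discrete group $K$ is denoted by $\Lambda(K)$. We say that $K$ is \emph{convex cocompact} if it acts cocompactly on a non-empty closed convex subset of $\hyp$. For a subgroup of a cocompact lattice this is equivalent to being quasiconvex.

Let $q$ be an anisotropic quadratic form of signature $(n+1,1)$ over a totally real number field, whose other Galois conjugates are definite. An example is $x_1^2+\dots+x_{n+1}^2-\sqrt2x_{n+2}^2$. A \emph{standard lattice} is a finite-index subgroup of the group of integral points of $SO_0(q)\cong M(\bar\R^n)$. From now on $G$ denotes such a group.

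A hyperplane of $\hyp$ is \emph{rational} if it is orthogonal to a vector defined over the field of $q$. Rational hyperplanes are dense among all hyperplanes. Each of them, and each non-empty intersection of them, is cocompact under its stabiliser in $G$.

\begin{thm}[Bergeron-Haglund-Wise \cite{BHW}, Haglund-Wise \cite{HW}]\label{special}
The group $G$ is virtually compact special. Every convex cocompact subgroup of $G$ is an intersection of finite-index subgroups, and is a retract of a finite-index subgroup.
\end{thm}

\begin{defi}
Let $P\subset G'\subset G$ be subgroups, and let $C\subset\hyp$ be $P$-invariant. We say that $(C,P)$ is \emph{$D$-separated} in $G'$ if $d(C,gC)\geq D$ for every $g\in G'-P$.
\end{defi}

\begin{lem}\label{separate}
Suppose that $P\subset G$ is convex cocompact and that $C$ is a closed $P$-invariant set with $C/P$ compact. For every $D>0$, the pair $(C,P)$ is $D$-separated in some finite-index subgroup of $G$ containing $P$.
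\end{lem}

\begin{proof}
The elements $g\in G-P$ with $d(C,gC)<D$ form finitely many double cosets $Pg_iP$. By Theorem \ref{special}, some finite-index subgroup contains $P$ and none of the $g_i$.
\end{proof}

Let $V$ be a rational hyperplane. Applying the lemma to the subgroup which preserves each side of $V$, we find a torsion-free normal subgroup of finite index in $G$ each of whose elements either preserves each side of $V$, or moves $V$ to distance at least $D$ from itself.

\subsection{Fibrings and actions of finite type}
A homomorphism to $\Z$ \emph{fibres} a group $A$ if its restriction to $A$ is non-zero and has finitely generated kernel. It then fibres every finite-index subgroup of $A$. More generally, we say that an action of $A$ on a set is of \emph{finite type} if there are finitely many orbits and all point stabilisers are finitely generated. Thus $\psi$ fibres $A$ if and only if the action of $A$ on $\Z$ by the translations $\psi(a)$ is of finite type.

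\begin{lem}\label{graph}
Suppose that $A$ acts on a connected graph with finitely many orbits of vertices and edges.
\begin{enumerate}
\item If the vertex stabilisers are finitely generated, then so is $A$.
\item Let $A$ also act on a set $X$. If each vertex stabiliser acts on $X$ with finite type, and each edge stabiliser has finitely many orbits in $X$, then the action of $A$ on $X$ is of finite type.
\end{enumerate}
\end{lem}

\begin{proof}
(1). The group is generated by the stabilisers of a set of representative vertices and finitely many further elements, one for each orbit of edges.

(2). Let $K=\Stab_A(x)$ for $x\in X$, and let $e$ be a vertex or an edge. The $K$-orbits in $Ae$ correspond to the double cosets $K\backslash A/\Stab_A(e)$, hence to the $\Stab_A(e)$-orbits in $Ax$. So $K$ has finitely many orbits of vertices and edges. Its vertex stabilisers are finitely generated by assumption, and (1) applies.
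\end{proof}

The next statement follows from the openness of the Bieri-Neumann-Strebel invariant.

\begin{thm}[\cite{BNS}]\label{open}
If $\psi$ fibres $A$ and $\chi\colon A\to\Z$ is any homomorphism, then $m\psi+\chi$ fibres $A$ for all large integers $m$.
\end{thm}

\subsection{Simultaneous fibring}
Let $P$ be a subgroup of a group $G'$. A subgroup of $G'$ \emph{avoids} $P$ if it meets every conjugate of $P$ trivially.

\begin{thm}[Wise \cite{Wi}, Agol-Groves-Manning \cite{AGM1, AGM2}]\label{filling}
Let $G'$ be a torsion-free, hyperbolic, virtually compact special group, and let $P$ be a malnormal quasiconvex subgroup. Let $B_1,\dots,B_s$ be quasiconvex subgroups avoiding $P$. Then $G'$ has a virtually compact special quotient in which $P$ has finite image and into which each $B_i$ injects.
\end{thm}

This combines two results on the quotients $G'/\langle\!\langle P'\rangle\!\rangle$, where $P'$ is normal of finite index in $P$. By the malnormal special quotient theorem \cite{Wi, AGM2}, they are virtually compact special whenever $P'$ lies in a certain finite-index subgroup of $P$. By \cite[\S4]{AGM1}, the induced filling of $B_i$, which here is $B_i$ itself, injects whenever $P'$ misses a certain finite subset of $P-\{1\}$. Both conditions can be met since $P$ is residually finite.

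A virtually compact special group has a finite-index subgroup which is residually finite rationally solvable, or RFRS \cite{Ag2}. For such a group $L$, let $\mathcal D(L)$ be its Linnell skew field. For any subgroup $A\subset L$, the dimension of $H_p(A;\mathcal D(L))$ is the $L^2$-Betti number $b_p^{(2)}(A)$.

For a homomorphism $\psi\colon L\to\R$, the Novikov ring $\Nov(L,\psi)$ consists of the formal sums $\sum a_gg$, with $a_g\in\Q$, whose support meets each set $\{\psi\leq c\}$ in a finite set. We use Sikorav's criterion (see \cite[\S3]{Ki} and \cite{BNS}): a non-zero $\psi\colon A\to\Z$ fibres a finitely generated group $A$ if $H_1(A;\Nov(A,\pm\psi))=0$ for both signs.

\begin{thm}[Kielak {\cite[Theorem 5.2]{Ki}}]\label{Kielak}
Let $L$ be a finitely generated RFRS group and $C_*$ a chain complex of free $\Q L$-modules. Suppose that for $p\leq1$, the module $C_p$ is finitely generated and $H_p(\mathcal D(L)\otimes_{\Q L}C_*)=0$. Then there are a finite-index subgroup $L'\subset L$ and a non-empty open set of $\psi\in H^1(L';\R)$ such that
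$$H_p(\Nov(L',\pm\psi)\otimes_{\Q L'}C_*)=0\quad\text{for } p\leq 1.$$
\end{thm}

\begin{pro}\label{simultaneous}
Let $G'$ and $P$ be as in Theorem \ref{filling}. Let $A_1,\dots,A_s$ be infinite finitely generated subgroups with $b_1^{(2)}(A_i)=0$, each contained in a quasiconvex subgroup avoiding $P$. Then there are a finite-index normal subgroup $\Gamma\subset G'$ and a homomorphism $\psi\colon\Gamma\to\Z$ which, for every $g\in G'$, vanishes on $\Gamma\cap gPg^{-1}$ and fibres each $\Gamma\cap gA_ig^{-1}$.
\end{pro}

\begin{proof}
Take a quotient $\bar G$ as in Theorem \ref{filling}, so that the $A_i$ are subgroups of $\bar G$. Let $L\subset \bar G$ be an RFRS subgroup of finite index. The groups $L\cap gA_ig^{-1}$, with $g\in\bar G$, form finitely many $L$-conjugacy classes. For a representative $A$ of each class, take a free resolution of $\Q$ over $\Q A$ which is finitely generated in degrees $0$ and $1$, and induce it to $\Q L$. Let $C_*$ be the direct sum of these complexes.

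Since $b_0^{(2)}(A)=b_1^{(2)}(A)=0$, Theorem \ref{Kielak} applies. It gives $L'$ and a rational class $\psi$, which we rescale to be integral. As a complex over $\Q L'$, the complex $C_*$ is a direct sum of complexes induced from free resolutions for groups $A'=L'\cap gA_ig^{-1}$, and every such group occurs up to $L'$-conjugacy. Hence $H_p(A';\Nov(L',\pm\psi))=0$ for $p=0,1$.

Splitting a formal sum into its parts supported on $A'$ and outside $A'$, we see that $\Nov(A',\pm\psi)$ is a direct summand of the $\Q A'$-module $\Nov(L',\pm\psi)$. Therefore $H_p(A';\Nov(A',\pm\psi))=0$ for $p=0,1$. The case $p=0$ shows that $\psi|_{A'}\neq0$, because $H_0(A';\Q A')=\Q$. By Sikorav's criterion, $\psi$ fibres $A'$.

Let $\Gamma$ be the preimage in $G'$ of the normal core of $L'$ in $\bar G$, and pull $\psi$ back to $\Gamma$. It vanishes on $\Gamma\cap gPg^{-1}$ since the image of this group in $\bar G$ is finite.
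\end{proof}

\section{Spines}

\begin{defi}
A \emph{spine} in $G$ is a pair $(Y,P)$, where $P$ is a torsion-free subgroup of $G$ and $Y\neq\hyp$ is a $P$-invariant subset of $\hyp$ satisfying the following.
\begin{enumerate}
\item $Y$ is a locally finite union of closed convex sets.
\item $Y$ is contractible and quasiconvex, and $Y/P$ is compact.
\end{enumerate}
A spine $(C,P)$ is a \emph{body} if $C$ is a convex codimension-zero submanifold with smooth boundary.
\end{defi}

\begin{lem}\label{body}
Let $(Y,P)$ be a spine.
\begin{enumerate}
\item There is a body $(C,P)$ with $Y\subset C$. In particular $P$ is convex cocompact.
\item If $(C,P)$ is $1$-separated in $G'$, then each component of $\hyp\setminus G'Y$ contains exactly one component of $\hyp\setminus G'C$.
\end{enumerate}
\end{lem}

\begin{proof}
The closed convex hull of a quasiconvex set lies in a bounded neighbourhood of that set. So $P$ is cocompact on the hull of $Y$. By the smoothing theorem for convex sets \cite{PP}, applied in $\hyp/P$, the hull is contained in a $P$-cocompact closed convex submanifold $C$ with smooth, possibly empty, boundary.

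The inclusion $Y/P\to C/P$ is a homotopy equivalence of compact absolute neighbourhood retracts, since both are aspherical with fundamental group $P$. Hence $Y\to C$ is a proper homotopy equivalence. As $H_c^{n+1}(Y)=0$, we have $C\neq\hyp$, which proves (1).

In (2), the sets $G'Y$ and $G'C$ are disjoint unions of translates indexed by $G'/P$. So $H_c^*(G'C)\to H_c^*(G'Y)$ is an isomorphism. By Alexander duality, so is $H_0(\hyp\setminus G'C)\to H_0(\hyp\setminus G'Y)$.
\end{proof}

\begin{lem}\label{unbounded}
Let $\mathcal C$ be a family of closed convex sets at mutual distances at least $3$, and let $V$ be a hyperplane or $\hyp$. Then the components of $V\setminus\bigcup\mathcal C$ form a locally finite family. On each of them, the distance to any given $C\in\mathcal C$ is unbounded.
\end{lem}

\begin{proof}
Let $x$ lie in a component $E$. At most one member of $\mathcal C$ comes within distance $1$ of $x$, and its intersection with $V$ is convex. So $E$ contains a closed half-ball of $V$ with radius $1$ and centre $x$. This implies local finiteness.

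It also shows that $x$ is the midpoint of a segment $[x_-,x_+]\subset E$ of length $2$. Consider the hyperplane which supports $C$ at its nearest point to $x$ and is orthogonal to the segment from that point to $x$. Let $s$ be the hyperbolic sine of the signed distance to it, positive at $x$. Since $s$ is a linear form in the hyperboloid model, $s(x_-)+s(x_+)=2\cosh(1)s(x)$. So one of the two endpoints satisfies
$$\sinh d(x_\pm,C)\geq\cosh(1)\sinh d(x,C).$$
Repeating this proves the second assertion.
\end{proof}

The following combination theorem is of the kind proved by Gitik \cite{Git} and Baker-Cooper \cite{BC}. We include a proof since we need to know the intersection pattern.

\begin{pro}\label{tree}
There is a constant $D_0\geq3$ with the following property. Let $\mathcal C$ be a family of closed convex sets at mutual distances at least $D_0$, and $\mathcal V$ a family of hyperplanes at mutual distances at least $1$. Join a member of $\mathcal C$ to a member of $\mathcal V$ by an edge if they intersect. Then the resulting graph is a forest, and the union of the members of any subtree is contractible and quasiconvex.
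\end{pro}

\begin{proof}
Let $\dots,C_{i-1},V_i,C_i,V_{i+1},\dots$ be a path without backtracking. Let $\sigma_i=[a_i,b_i]$ be the shortest segment from $C_{i-1}$ to $C_i$. These two sets lie beyond the hyperplanes orthogonal to $\sigma_i$ at its ends. Hence there is a universal $t_0$ such that any segment joining them passes within $1/4$ of each point of $\sigma_i$ at distance at least $t_0$ from both ends. One such segment lies in $V_i$.

Suppose that $D_0\geq 2t_0$. Since $d(V_i,V_{i+1})\geq1$, the points of $\sigma_i$ and $\sigma_{i+1}$ at distance $t_0$ from $C_i$ are at least $1/2$ apart. Moreover, if $b_i\neq a_{i+1}$, both segments make angles at least $\pi/2$ with $[b_i,a_{i+1}]\subset C_i$.

It follows that $\sigma_i\cup[b_i,a_{i+1}]\cup\sigma_{i+1}$ is a $(1,c)$-quasigeodesic for a universal $c$. When $d(b_i,a_{i+1})\geq1$, this is a standard consequence of the angle condition. The configurations with $d(b_i,a_{i+1})\leq1$ form a compact set up to isometry, and in none of them are the two rays which leave $C_i$ along $\sigma_i$ and $\sigma_{i+1}$ asymptotic.

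By the local-to-global principle, if $D_0$ is large, the concatenation of all these segments is a quasigeodesic with universal constants. A cycle in the graph would give a bounded bi-infinite quasigeodesic. So the graph is a forest.

The concatenation stays in a uniform neighbourhood of the union of the $C_i$ and the $V_i$. Any two points of the union $Y$ of a subtree are joined by such a concatenation together with at most four segments in $Y$. So $Y$ is quasiconvex. It is contractible by the nerve theorem.
\end{proof}

The assumption $n\geq 3$ is essential in the next theorem. Its proof rests on the spectral gap for $1$-forms on $\hyp$ (see \cite{DX}).

\begin{thm}\label{vanishing}
For every body $(C,P)$ there is $D\geq3$ with the following property. Suppose that $(C,P)$ is $D$-separated in a torsion-free finite-index subgroup $G'$ of $G$. Then the stabiliser $A\subset G'$ of any component $U$ of $\hyp\setminus G'C$ is infinite and finitely generated, and $b_1^{(2)}(A)=0$.
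\end{thm}

\begin{proof}
By Lemma \ref{unbounded}, $A$ acts freely and cocompactly on the non-compact connected manifold $\bar U$. So $A$ is infinite and finitely generated. A contractible free $A$-complex is obtained from $\bar U$ by attaching cells of dimension at least $2$. Hence $b_1^{(2)}(A)\leq b_1^{(2)}(\bar U;A)$. By the $L^2$-Hodge-de Rham theorem for manifolds with boundary \cite[Chapter 1]{Lu}, it suffices to show that a smooth square-integrable $1$-form $\alpha$ on $\bar U$ vanishes if $d\alpha=0$, $\delta\alpha=0$ and its normal component on $\partial\bar U$ is zero.

\begin{cl}\label{gap}
Let $E$ be the closure of a component of $\hyp\setminus C$, or of the complement of a horoball. There is a constant $c$, depending only on $C$, such that
$$\|\eta\|\leq c(\|d\eta\|+\|\delta\eta\|)$$
for every compactly supported smooth $1$-form $\eta$ on $E$ whose normal component on $\partial E$ is zero. The norms are $L^2$-norms.
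\end{cl}

\begin{proof}
The normal exponential map identifies $E$ with $\partial E\times[0,\infty)$. The principal curvatures of $\partial E$ are non-negative and bounded. So the metric is uniformly comparable to $dt^2+e^{2t}g_0$, where $g_0$ is the metric of $\partial E$.

For a compactly supported $p$-form $\omega$, set
$$I\omega=-\int_t^\infty\iota_{\partial/\partial s}\,\omega\,ds .$$
Cartan's formula gives $\omega=dI\omega+Id\omega$. For $a>0$ and a compactly supported function $f$ on $[0,\infty)$, integration by parts gives Hardy's inequality
$$\int_0^\infty\Big(\int_t^\infty f\Big)^2e^{at}\,dt\leq\frac4{a^2}\int_0^\infty f^2e^{at}\,dt.$$
The squared norm of a $(p-1)$-form with no $dt$ component carries the weight $e^{at}$ with $a=n-2(p-1)$. Since $n\geq3$, this is positive for $p=1,2$. Hence $\|I\omega\|\leq c\|\omega\|$ in these degrees. Using the boundary condition, we obtain
$$\|\eta\|^2=\langle\delta\eta,I\eta\rangle+\langle\eta,Id\eta\rangle\leq c\|\eta\|(\|\delta\eta\|+\|d\eta\|),$$
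which proves the claim.
\end{proof}

Every compact set misses some horoball, so the inequality also holds for compactly supported forms on $\hyp$. By using cut-off functions with small gradient, we may replace compact support by the square-integrability of $\eta$, $d\eta$ and $\delta\eta$.

Choose a smooth function $\varphi\colon\bar U\to[0,1]$ of the distance to $\partial\bar U$ which is $1$ near $\partial\bar U$, vanishes at distance at least $D/3$, and has $|d\varphi|\leq4/D$. The form $\varphi\alpha$ is supported in disjoint collars of the boundary components, and each collar lies in a translate of a set $E$ as in Claim \ref{gap}. The form $(1-\varphi)\alpha$ extends by zero to $\hyp$. For both forms, the norms of the images under $d$ and $\delta$ are at most $4\|\alpha\|/D$. Therefore $\|\alpha\|\leq c'\|\alpha\|/D$, where $c'$ depends only on $C$. If $D>c'$, then $\alpha=0$.
\end{proof}

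\section{The Fibring Theorem}

We wish to fibre the complement of a spine by a class which vanishes on the spine. Proposition \ref{simultaneous} cannot be applied directly, since the complement and the spine have their boundary subgroups in common. The following key lemma cuts the complement into pieces to which it does apply.

\begin{lem}\label{key}
Let $(Y,P)$ be a spine in $G$. There are a torsion-free finite-index subgroup $G'\subset G$, rational hyperplanes $V_1,\dots,V_k$ and bodies $(C_j,P_j)$ with
$$Y\subset C_0\subset\dots\subset C_k,\qquad P_0\subset\dots\subset P_k\subset G',$$
where $P_0$ has finite index in $P$, having the properties below. We call the components of $\hyp\setminus G'C_j$ \emph{$j$-regions}, and those of $G'V_j\setminus G'C_{j-1}$ \emph{$j$-walls}.
\begin{enumerate}
\item Each $(C_j,P_j)$ is $3$-separated in $G'$, and distinct $G'$-translates of $V_j$ are disjoint. The subgroup $P_0$ is malnormal in $G'$.
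\item Each component of $\hyp\setminus G'Y$ contains exactly one $0$-region. For $j\geq1$, each component of $\hyp\setminus G'(C_{j-1}\cup V_j)$ contains exactly one $j$-region.
\item The stabiliser in $G'$ of each wall contains an infinite cyclic group avoiding $P_0$.
\item The stabiliser $A\subset G'$ of each $k$-region is infinite and finitely generated, has $b_1^{(2)}(A)=0$, and lies in a convex cocompact subgroup of $G'$ avoiding $P_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a body $(C_0,P)$ containing $Y$. The unit vectors tangent to complete geodesics in $C_0$ form a compact set modulo $P$. So there are finitely many rational hyperplanes meeting $C_0$ such that each of these geodesics crosses a $P$-translate of one of them transversally.

By Lemma \ref{separate}, there is a torsion-free normal subgroup $G_0$ of finite index in $G$ under which the distinct translates of any one of these hyperplanes are at distance at least $1$. Put $P_0=P\cap G_0$, and enlarge the list of hyperplanes by applying coset representatives of $P_0$ in $P$. Since $G_0$ is normal, the new hyperplanes $V_1,\dots,V_k$ have the same property. Moreover,
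\begin{equation}\label{crossing}
\text{every complete geodesic in $C_0$ crosses a $P_0$-translate of some $V_j$.}
\end{equation}

Suppose that $G_{j-1}$ and $(C_{j-1},P_{j-1})$ have been defined, with $P_{j-1}\subset G_{j-1}$. Choose a finite-index subgroup $G_j\subset G_{j-1}$ containing $P_{j-1}$ in which $(C_{j-1},P_{j-1})$ is $D_0$-separated. Let $Y_j$ be the component of $G_j(C_{j-1}\cup V_j)$ containing the connected set $C_{j-1}\cup V_j$, and put $P_j=\Stab_{G_j}(Y_j)$. Then $P_{j-1}\subset P_j$, and
\begin{equation}\label{Yj}
Y_j=P_j(C_{j-1}\cup V_j).
\end{equation}
Since $P_j$ also contains $\Stab_{G_j}(V_j)$, the quotient $Y_j/P_j$ is compact. We have $Y_j\neq\hyp$, because countably many hyperplanes cannot cover the non-empty open set $\hyp\setminus G_jC_{j-1}$. By Proposition \ref{tree}, $(Y_j,P_j)$ is a spine. Let $(C_j,P_j)$ be a body containing it.

Finally, choose a finite-index subgroup $G'\subset G_k$ containing $P_k$ in which $(C_k,P_k)$ is $D$-separated, for the constant $D$ of Theorem \ref{vanishing}.

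(1). The first two statements hold by construction. They imply that a non-trivial element of $G'$ lies in $gP_0g^{-1}$, for $g\in G'$, if and only if its axis lies in $gC_0$. Hence $P_0$ is malnormal.

(2). This follows from Lemma \ref{body} and (\ref{Yj}).

(3). Let $E$ be a $j$-wall. By Lemma \ref{unbounded} the $j$-walls form a locally finite family, so $E$ lies within bounded distance of an orbit of $\Stab_{G'}(E)$. By the same lemma, this group preserves no translate of $C_{j-1}$. So it is contained in no conjugate of $P_0$.

Suppose that each of its elements lies in some conjugate of $P_0$. Then it contains elements $a,b$ whose axes lie in two different translates of $C_0$. As $m\to\infty$, the axis of $a^mb^m$ converges to the geodesic from the repelling fixed point of $b$ to the attracting fixed point of $a$. For large $m$ it passes within distance $1$ of both translates, and so by (1) it lies in no translate of $C_0$. This is a contradiction. Thus some element of $\Stab_{G'}(E)$ has an axis lying in no translate of $C_0$, and it generates a group avoiding $P_0$.

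(4). Only the last statement is not contained in Theorem \ref{vanishing}. A $k$-region lies in a component $O$ of the complement of $G'(V_1\cup\dots\cup V_k)$. The group $B=\Stab_{G'}(O)$ contains $A$ and acts cocompactly on the convex set $\bar O$. The axes of its elements lie in $\bar O$, so they cross no translate of any $V_j$. By (\ref{crossing}), $B$ avoids $P_0$.
\end{proof}

We are now in a position to prove the main theorem.

\begin{thm}\label{main}
Let $n\geq3$, and let $(Y,P)$ be a spine in a standard lattice $G\subset M(\bar\R^n)$. Put $W=Y/P$. Then there are a torsion-free finite-index subgroup $\Gamma\subset G$ and a $\Gamma$-invariant, locally finite, disjoint union $\widetilde W$ of $G$-translates of $Y$ such that the following hold for $M=\hyp/\Gamma$ and $W'=\widetilde W/\Gamma\subset M$.
\begin{enumerate}
\item There is a finite covering $\pi\colon W'\to W$, locally induced by elements of $G$.
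\item For every $\chi\in H^1(W;\Z)$ there is a class $\Psi\in H^1(M;\Z)$ which restricts to $\pi^*\chi$ on $W'$ and fibres the stabiliser in $\Gamma$ of every component of $\hyp\setminus\widetilde W$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{special}, after passing to a finite-index subgroup, we may assume that there is a retraction $\rho\colon G\to P$. Apply Lemma \ref{key}. By Lemma \ref{unbounded}, there are finitely many $G'$-orbits of regions and of walls.

Take the stabiliser of one $k$-region from each orbit, and a cyclic group as in Lemma \ref{key}-(3) for one wall from each orbit. These satisfy the hypotheses of Proposition \ref{simultaneous} for $P_0\subset G'$. We obtain $\Gamma\subset G'$ and $\psi\colon\Gamma\to\Z$ such that
\begin{itemize}
\item[(a)] $\psi$ vanishes on $\Gamma\cap gP_0g^{-1}$ for every $g\in G'$;
\item[(b)] $\psi$ is non-zero on the stabiliser in $\Gamma$ of every wall;
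\item[(c)] $\psi$ fibres the stabiliser in $\Gamma$ of every $k$-region.
\end{itemize}
Put $\widetilde W=G'Y$. The finite covering $Y/P_0$ of $W$ embeds in $\hyp/G'$, and $W'$ is its preimage in $M$. This proves (1).

\begin{cl}\label{induction}
For every $j$, the class $\psi$ fibres the stabiliser in $\Gamma$ of every $j$-region.
\end{cl}

\begin{proof}
We use downward induction on $j$, starting from (c). Let $U$ be a $(j-1)$-region. The $j$-walls in $U$ form a locally finite family of disjoint properly embedded hypersurfaces. The graph dual to them is connected.

By Lemma \ref{key}-(2), its vertices correspond equivariantly to the $j$-regions in $U$. So $\Stab_\Gamma(U)$ has finitely many orbits of vertices and edges, and $\psi$ fibres the vertex stabilisers by induction. By (b), $\psi$ is non-zero on the edge stabilisers. The claim follows from Lemma \ref{graph}-(2), applied to the translation action on $\Z$.
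\end{proof}

By Claim \ref{induction} and Lemma \ref{key}-(2), $\psi$ fibres the stabiliser of every component of $\hyp\setminus\widetilde W$. These components form finitely many $\Gamma$-orbits. Regard $\chi$ as a homomorphism $P\to\Z$. By Theorem \ref{open}, for large $m$ the class
$$\Psi=m\psi+(\chi\circ\rho)|_\Gamma$$
also fibres all their stabilisers. By (a), $\psi$ restricts to zero on $W'$. The class $\chi\circ\rho$ on $\hyp/G'$ restricts on $Y/P_0$ to the pull-back of $\chi$. Hence $\Psi|_{W'}=\pi^*\chi$, and we have proved (2).
\end{proof}

\begin{rem}
The theorem is false for $n=2$, since the argument of \S5.1 would then contradict Ahlfors' finiteness theorem.
\end{rem}

\section{Applications}

In this section, a \emph{region} is a component of $\hyp\setminus\widetilde W$, in the notation of Theorem \ref{main}.

\subsection{Infinitely many components}

\begin{proof}[Proof of Theorem \ref{failure}-(1)]
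Apply Theorem \ref{main} to a rational hyperplane $Y$, a torsion-free finite-index subgroup $P$ of its stabiliser, and $\chi=0$. Let $U$ be a region, let $A=\Stab_\Gamma(U)$, and put $K_1=A\cap\ker\Psi$. This group is finitely generated, and $A/K_1\cong\Z$.

The set $\bar U$ is convex and $A$-cocompact. So $\Omega(A)$ is the disjoint union of the round balls cut off by the boundary hyperplanes of $U$. The stabiliser in $A$ of each ball acts on it cocompactly, and lies in $K_1$ because $\Psi|_{W'}=0$. Thus $K_1$ is an infinite normal subgroup of $A$, and $\Omega(K_1)=\Omega(A)$. Each $A$-orbit of balls splits into $K_1$-orbits indexed by $A/K_1$, and there are infinitely many of these.
\end{proof}

\subsection{Two crossing hypersurfaces}
The spines for the other applications come from finite coverings of the complex in the next lemma. A finite connected covering of $Y/P$ is again the quotient of a spine. The method of making hypersurfaces non-separating is that of Lubotzky \cite{Lub}.

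\begin{lem}\label{cross}
There is a spine $(Y,P)$ in $G$, with $Y$ a union of rational hyperplanes, such that $W_0=Y/P$ has the following form.
\begin{enumerate}
\item $W_0$ is the union of two closed orientable hyperbolic $n$-manifolds $\Sigma_0$ and $S_0$, which cross orthogonally along one connected two-sided totally geodesic hypersurface $R$.
\item Each of $\Sigma_0$ and $S_0$ contains a closed connected two-sided hypersurface, called its \emph{marker}, which is disjoint from $R$ and whose union with $R$ does not separate it.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V,V'$ be orthogonal rational hyperplanes and put $\widetilde R=V\cap V'$. Take a torsion-free finite-index subgroup $N_0\subset G$ each of whose elements either preserves each side of $V$ or moves $V$ by at least $D_0$, and likewise for $V'$.

The translates of $\widetilde R$ under $T_0=\Stab_{N_0}(V)$ are disjoint. They cut $V$ into finitely many orbits of pieces. Each piece is the universal covering of a compact hyperbolic manifold with non-empty geodesic boundary, so it has infinitely many boundary components. Choose three of them in one piece from each orbit. By Theorem \ref{special}, applied to the stabiliser of $\widetilde R$, there is a normal subgroup $N$ of finite index in $N_0$ under which the three are inequivalent in each case.

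Put $T=T_0\cap N$ and $\Sigma_0=V/T$. Consider the graph dual to the image of $T_0\widetilde R$ in $\Sigma_0$. All its vertices have valence at least $3$, so it has two edges outside a maximal tree. Since $T_0/T$ is transitive on its edges, we may assume that one of them corresponds to the image $R$ of $\widetilde R$. The other gives a marker. Choose $N$ so small that the same holds for $T'=\Stab_N(V')$ and $S_0=V'/T'$.

Put $P=\langle T,T'\rangle$ and $Y=P(V\cup V')$. By Proposition \ref{tree}, the intersection graph of the $N$-translates of $V$ and $V'$ is a forest. The $P$-orbit of the edge joining $V$ to $V'$ is a subtree with union $Y$. The group $P$ acts on this subtree with a single orbit of edges, and with vertex stabilisers $T$ and $T'$. Hence $(Y,P)$ is a spine with the required quotient.
\end{proof}

For such spines, we call the components of the preimage of $R$ \emph{ridges}, and the components of their complement \emph{facets}. We use these words both in coverings of $W_0$ and in $\widetilde W$. Four facets meet along each ridge of $\widetilde W$.

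\subsection{Proper conjugation}

\begin{proof}[Proof of Theorem \ref{failure}-(2)]
Let $W$ be the double covering of $W_0$ dual to the union of the marker of $\Sigma_0$ and a parallel copy of $R$ in $S_0$. It has two ridges $R_1,R_2$. Over $\Sigma_0$ it has a single facet $F$, which abuts each ridge from both sides. Over $S_0$ it has two facets $F'$ and $F''$. Each of these is a copy of $S_0\setminus R$ running from $R_1$ to $R_2$. Orient $F$ and $F'$, and orient the ridges as the boundary of $F'$.

We define an infinite cyclic covering $\widehat W\to W$. Take copies $F(x)$, $F'(x)$, $R_1(x)$, $R_2(x)$ for $x\in\Z$, and glue them so that
\begin{equation}\label{boundary}
\begin{split}
\partial F(x)&=R_1(x-1)-R_1(x)-R_2(x-2)+R_2(x),\\
\partial F'(x)&=R_1(x)+R_2(x).
\end{split}
\end{equation}
Over $F''$ take the connected infinite cyclic covering dual to the marker, and attach it equivariantly to the ridges. Let $\chi\in H^1(W;\Z)$ be the class of $\widehat W$. Take $\Gamma$ and $\Psi$ from Theorem \ref{main}, and put $\Gamma_0=\ker\Psi$.

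Since $\Psi|_{W'}=\pi^*\chi$, there is a $\Psi$-equivariant map $\widetilde W\to\widehat W$ over $W$. It gives each facet of $\widetilde W$ a \emph{type} $F(x)$, $F'(x)$ or $F''$, and $g\in\Gamma$ adds $\Psi(g)$ to $x$.

\begin{cl}\label{infinite}
$\Gamma_0$ is not finitely generated.
\end{cl}

\begin{proof}
By (\ref{boundary}), the chain $\sum_x(-2)^x\big(F(x)+3F'(x)\big)$ is a locally finite cycle. Its lift to $\hyp$ bounds. This means that there is a non-constant function $h$ from the set of regions to $\Q$ whose jump across each oriented facet is the coefficient of that facet. By equivariance,
$$h(gU)=(-2)^{\Psi(g)}h(U)+b(g)$$
with $b(g)$ independent of $U$. This defines an affine action of $\Gamma$ on $\Q$.

The additive group $b(\Gamma_0)$ is mapped onto itself by multiplication by each $(-2)^{\Psi(g)}$. If $\Gamma_0$ is finitely generated, it follows that $b(\Gamma_0)=0$. Then $\Gamma$ acts on $\Q$ through a cyclic group, and all elements with $\Psi\neq0$ have the same unique fixed point. Every region is stabilised by such an element. So $h$ is constant, which is a contradiction.
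\end{proof}

Let $\Delta$ be the connected graph whose vertices are the regions and whose edges are the facets of $\widetilde W$. By Theorem \ref{main}, $\Gamma_0$ has finitely many orbits of vertices, with finitely generated stabilisers. It has finitely many orbits of edges of each type. For the type $F''$, this is because $\Psi$ is non-zero on the stabiliser of each such facet.

Fix a region $U$. For $a\in\Z$, let $\Delta_a$ be obtained from $\Delta$ by deleting the edges of types $F(x)$ and $F'(x)$ with $x<a$. Let $K(a)$ be the stabiliser in $\Gamma_0$ of the component of $\Delta_a$ containing $U$.

\begin{cl}\label{finite}
$K(a)$ is finitely generated.
\end{cl}

\begin{proof}
Let $\Delta'_a$ have all the vertices, but only the edges of types $F''$, $F(a)$ and $F(a+1)$. By Lemma \ref{graph}-(1), it suffices to show that the two ends of every edge of $\Delta_a$ are joined in $\Delta'_a$.

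The four facets around a ridge form a closed path in $\Delta$. A facet of type $F'(x)$ has a ridge over $R_1(x)$, where the other three facets have types $F(x)$, $F(x+1)$ and $F''$. A facet of type $F(x+2)$ has a ridge over $R_2(x)$, where the other three have types $F(x)$, $F'(x)$ and $F''$. The assertion follows by induction, in the order $F'(a)$, $F(a+2)$, $F'(a+1)$, $F(a+3)$, and so on.
\end{proof}

We have $K(a+1)\subset K(a)$, and $\bigcup_aK(a)=\Gamma_0$ since $\Delta$ is connected. Choose $t\in\Stab_\Gamma(U)$ with $\Psi(t)>0$. Then $tK(a)t^{-1}=K(a+\Psi(t))$. Put $K_2=K(0)$. We obtain
$$tK_2t^{-1}\subset K_2,\qquad\bigcup_{m\geq0}t^{-m}K_2t^m=\Gamma_0.$$
By Claims \ref{infinite} and \ref{finite}, the inclusion is proper. The group $\langle K_2,t\rangle=\langle\Gamma_0,t\rangle$ has finite index in $\Gamma$.
\end{proof}

\begin{rem}
Thus in every dimension at least four there is a closed hyperbolic manifold whose fundamental group is a strictly ascending HNN extension of a finitely generated group. Its Bieri-Neumann-Strebel invariant is not antipodally symmetric, in contrast with that of a $3$-manifold group \cite{BNS}.
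\end{rem}

\subsection{Combination of fibres}
Let $a+m\Z$ and $a'+m'\Z$ be disjoint residue classes, with $m,m'>0$. The involution of $\Z$ which exchanges $a+mx$ with $a'+m'x$ for all $x\in\Z$, and fixes the other integers, is called a \emph{class transposition}. The term is due to Kohl \cite{Ko}, but we allow arbitrary representatives $a,a'$.

We now glue the infinite cyclic coverings given by Theorem \ref{main} to each other according to such involutions.

\begin{thm}\label{combination}
Let $Q$ be generated by class transpositions $y_1,\dots,y_s$. Then there are a torsion-free finite-index subgroup $\Gamma\subset G$, a non-empty $\Gamma$-invariant locally finite family $\mathcal V$ of disjoint rational hyperplanes, and an action of $\Gamma$ on $\Z$ by computable permutations, with the following properties.
\begin{enumerate}
\item The stabiliser of each member of $\mathcal V$ acts as a finite-index subgroup of $Q$, up to conjugation by a computable permutation.
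\item The stabiliser of each component of $\hyp\setminus\bigcup\mathcal V$ acts with finite type.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mu$ be a common multiple of all the moduli. Let $\mathcal T\cong\Z^\mu$ be the group of permutations which translate each residue class modulo $\mu$ by a multiple of $\mu$. Suppose that $y_i$ exchanges $a+m\Z$ with $a'+m'\Z$. Let $u_i\in\mathcal T$ translate these classes by $\mu m$ and $\mu m'$ respectively, and all other integers by $\mu$. Then $u_i$ commutes with $y_i$, and every non-trivial power of $u_i$ has finitely many orbits.

Let $W$ be the $s$-fold cyclic covering of $W_0$ dual to the marker of $\Sigma_0$. It consists of a connected covering $\Sigma$ of $\Sigma_0$ and disjoint copies $S_1,\dots,S_s$ of $S_0$. The copy $S_i$ crosses $\Sigma$ along a ridge $R_i$, and $\Sigma\setminus\bigcup R_i$ is connected.

Form a covering $\widehat W\to W$ from $W\times\Z$ by cutting over the marker of each $S_i$ and regluing by $u_i$. Its monodromy is a class $\chi\in H^1(W;\mathcal T)$. Since $y_i$ commutes with $u_i$, it defines an involution of the part of $\widehat W$ lying over $S_i$.

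Apply Theorem \ref{main} to each of the $\mu$ coordinates of $\chi$. We obtain $\Psi\colon\Gamma\to\mathcal T$, and hence a covering $\widehat M_0\to M$ with fibre $\Z$. Its restriction to $W'$ is the pull-back of $\widehat W$. The stabiliser of each region acts on each residue class modulo $\mu$ through a coordinate of $\Psi$, so it acts on $\Z$ with finite type.

The sets $\pi^{-1}(S_i)$ are disjoint closed hypersurfaces of $M$. Cut $\widehat M_0$ over each of them and reglue by the involution $y_i$. The result is a new covering $\widehat M\to M$ with fibre $\Z$. Its structure group $\langle\mathcal T,Q\rangle$ consists of computable permutations. We let $\Gamma$ act on $\Z$ by its monodromy, and let $\mathcal V$ consist of the hyperplanes lying over $\Sigma$.

Over $\pi^{-1}(\Sigma)$, the covering $\widehat M$ is pulled back from $\Sigma\times\Z$ reglued by $y_i$ over each $R_i$. The latter covering has monodromy group $Q$, because $\Sigma\setminus\bigcup R_i$ is connected. This proves (1).

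A component of $\hyp\setminus\bigcup\mathcal V$ is cut into regions by the facets lying over the $S_i$. The regluing has not changed the covering over a region, or the covering induced on a facet from either side. So the stabilisers of regions still act with finite type. The stabiliser of a facet over $S_i$ acts as a conjugate of a non-trivial subgroup of $\langle u_i\rangle$, since the marker does not separate $S_i\setminus R_i$. Hence it has finitely many orbits. Now (2) follows from Lemma \ref{graph}-(2).
\end{proof}

\subsection{Maximal subgroups}
A permutation group is \emph{highly transitive} if it is $l$-transitive for every $l$, that is, if it is dense in the full symmetric group. Since $\mathrm{Sym}(\Z)$ has no proper closed subgroup of finite index, this property passes to finite-index subgroups.

\begin{lem}\label{transitive}
There is a highly transitive group generated by finitely many class transpositions.
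\end{lem}

\begin{proof}
Thompson's group $\mathsf V$ acts on $\Z$ by prefix replacements of $2$-adic expansions. Its elements are the permutations made of finitely many maps $a+2^ex\mapsto a'+2^{e'}x$, with $0\leq a<2^e$ and $0\leq a'<2^{e'}$. This group is finitely generated and simple \cite{CFP}. The class transpositions of this form generate a normal subgroup, so finitely many of them generate $\mathsf V$. Let $Q$ be generated by these and by $4x\leftrightarrow4x+5$.

Following this last generator by $4x\leftrightarrow4x+1$ translates $4\Z$ by $4$, translates $1+4\Z$ by $-4$, and fixes the rest. Conjugate this element by $\mathsf V$. We see that for $e\geq2$ and any two classes modulo $2^e$, some element of $Q$ translates the first by $2^e$ and the second by $-2^e$, and fixes the rest.

Let $(x_i)$ and $(x_i')$ be $l$-tuples of distinct integers. Choose $e\geq2$ such that $2^e>l$ and the entries of each tuple are distinct modulo $2^e$. An element of $\mathsf V$ moves each $x_i$ into the class of $x_i'$. We then move it to $x_i'$ by the elements just described, taking as the second class one which contains no $x_j'$.
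\end{proof}

\begin{proof}[Proof of Theorem \ref{failure}-(3)]
Apply Theorem \ref{combination} to the group of Lemma \ref{transitive}. The stabiliser of each member of $\mathcal V$ is highly transitive on $\Z$, and hence so is $\Gamma$. By Lemma \ref{graph}-(2), applied to the tree dual to $\mathcal V$, the group $K_3=\Stab_\Gamma(0)$ is finitely generated. It has infinite index, and it is maximal because a $2$-transitive action is primitive.
\end{proof}

\subsection{The discreteness problem}
The encoding of machines in the next lemma is Conway's \cite{Con}.

\begin{lem}\label{machine}
There is a group $Q$ generated by finitely many class transpositions which has a non-recursive orbit in $\Z$.
\end{lem}

\begin{proof}
Take a deterministic two-counter machine for which the set of halting initial configurations is not recursive \cite{Mi}. By adding states, we may assume that it empties both counters before reaching its unique halting state, and that no instruction leads from a state to itself. Number the states $0,\dots,m-1$. Encode the state $a$ with counter values $i,j$ by the integer $a+m2^i3^j$.

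Let $p$ be $2$ or $3$ according to the counter concerned. An increment is the map $a+mx\mapsto a'+mpx$. A conditional decrement consists of the maps
$$a+mpx\mapsto a'+mx,\qquad a+m(px+b)\mapsto a''+m(px+b)\quad(0<b<p).$$
Each of these joins two disjoint residue classes, and so defines a class transposition. Let $Q$ be the group they generate.

Together the maps form a partial function $\phi$ on $\Z$, and the orbits of $Q$ are the components of the graph with edges $\{x,\phi(x)\}$. The code $e$ of the halting configuration is not in the domain of $\phi$. So $x\in Qe$ if and only if some iterate of $\phi$ takes $x$ to $e$. Hence $Qe$ is not recursive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{undecidable}]
Apply Theorem \ref{combination} to the group of Lemma \ref{machine}. Let $O$ be a component of $\hyp\setminus\bigcup\mathcal V$, and let $V$ be one of its boundary hyperplanes. Put $A=\Stab_\Gamma(O)$ and $J=\Stab_A(V)$. Each orbit of $Q$ is a finite union of orbits of any finite-index subgroup. So $J$ has a non-recursive orbit $Je$. The group $K=\Stab_A(e)$ is finitely generated by Theorem \ref{combination}-(2).

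No algorithm decides whether a word in the generators of $A$ represents an element of $JK$. For otherwise we could enumerate $Ae\setminus Je$. We can also enumerate $Je$ and the finitely many other orbits of $A$, so $Je$ would be recursive.

Let $r$ be the reflection in $V$, and let $H$ be the open half-space bounded by $V$ which is disjoint from $O$. Let $N$ be the kernel of the action of $A$ on $\Z$. It contains the stabiliser of a ridge in $V$, so it is an infinite normal subgroup and $\Lambda(N)=\Lambda(A)$. By Lemma \ref{unbounded}, $\Lambda(A)$ is not contained in the sphere at infinity of $V$. So some loxodromic element $h\in rNr$ has a fixed point $\xi$ in the open ball at infinity of $H$.

The group $J$ acts freely and discontinuously on this ball. Choose a small half-space $H'\subset H$ whose open ball at infinity contains $\xi$, and which is disjoint from its translates by $J-\{1\}$. Choose an algebraic point $\eta$ in that smaller ball, not fixed by $h$. Let $f$ be the pure dilation with fixed points $\xi,\eta$ and with a rational multiplier so large that all non-trivial powers of $f$ send the complement of $H'$ into $H'$.

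The point $\xi$ is algebraic, being an eigenline of $h$. So the matrices of $A$, $r$ and $f$, written in $O(n+1,1)$, have their entries in one real number field $\mathbb F$. For $g\in A$ put
$$\Gamma_g=\langle K,\ rKr,\ g^{-1}fg\rangle\subset M(\bar\R^n).$$
A finite generating set of $\Gamma_g$ can be computed from a word for $g$. The theorem therefore follows from the next claim.

\begin{cl}
$\Gamma_g$ is discrete if and only if $g\notin JK$.
\end{cl}

Suppose that $g=jk$ with $j\in J$ and $k\in K$. Then $\Gamma_g$ contains $j^{-1}fj$. Since $j$ commutes with $r$ and normalises $N\subset K$, the group $\Gamma_g$ also contains $j^{-1}hj$. These two loxodromic elements have exactly one common fixed point. So $\Gamma_g$ is not discrete.

Suppose next that $g\notin JK$. Then $H$ and $g^{-1}H$ are not $K$-equivalent. So the distinct $K$-translates of $H$ and of $g^{-1}H'$ are disjoint from each other and from $O$. Attach the group $\langle krk^{-1}\rangle$ to $kH$, and the group $\langle kg^{-1}fgk^{-1}\rangle$ to $kg^{-1}H'$. Each of these groups depends only on its half-space, and its non-trivial elements send the exterior of that half-space into it.

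The group $L$ generated by all of them is normalised by $K$, and $\Gamma_g\subset LK$. By Klein's combination argument (see \cite{Mas}), every non-trivial element of $L$ moves $O$ into one of the half-spaces. On the other hand $K$ preserves $O$. So every element of $LK$ close to the identity lies in the discrete group $K$. Hence $\Gamma_g$ is discrete. This proves the claim and the theorem.
\end{proof}

\end{document}
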